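# Local Search for Survivable Network Design, and a Constant Factor for Metric Vertex Connectivity

Claude

*Autonomous unpublished manuscript*

## Abstract

In *Survivable Network Design* we look for a cheapest network that joins each given pair of vertices by a prescribed number of disjoint paths. Iterative LP rounding gives a 2-approximation for edge-disjoint paths. Algorithms that do not solve linear programs have lost a factor of order $\log k$, where $k$ is the largest requirement, even when edges may be bought repeatedly.

We give a local-search algorithm with a constant locality gap for arbitrary requirements in arbitrary graphs, when edges may be bought repeatedly. It maintains a collection of trees and adds or drops one tree at a time.

We then obtain a constant-factor approximation for *vertex*-disjoint paths with metric costs, arbitrary requirements, and no parallel edges. This improves the $O(\log k)$ ratio of Cheriyan and Vetta from 2005.

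## 1 Introduction

An instance of Survivable Network Design (SND) consists of a graph with edge lengths $d_e$ and a set of *demands* $\{s,t\}$ with integer requirements $1\le r(s,t)\le k$. We want a network of least total length with $r(s,t)$ disjoint $s$–$t$ paths for every demand. We study three versions.

- In *Multi-SND* the graph is arbitrary, we may buy any number of copies of an edge, and the paths must be edge-disjoint.
- In *Metric Edge-SND* the graph is complete, $d$ is a metric, each edge may be bought once, and the paths must be edge-disjoint.
- *Metric Vertex-SND* is like Metric Edge-SND, except that the paths must be internally vertex-disjoint.

For $k=1$ all three are the Steiner Forest problem.

Agrawal, Klein and Ravi [AKR95] gave a $2\lceil\log_2(k+1)\rceil$-approximation for Multi-SND, and later primal-dual algorithms also lose a logarithm [GW95, GGP+94]. Jain [Jai01] reached the factor 2 by rounding a sequence of linear programs. These programs can be solved approximately by multiplicative weights [FKPS16], but no constant factor was known without them; see also Open Problem 4 in [WS11]. Groß et al. [GGK+18] designed a local search for Steiner Forest, in part as a step towards a combinatorial algorithm for SND. Our first result is such an algorithm for Multi-SND.

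**Theorem 1.** *Multi-SND has a non-oblivious local-search algorithm with a constant locality gap. A deterministic polynomial-time implementation, which solves no linear program, finds a solution within a constant factor of the cut relaxation.*

For Metric Vertex-SND, the best previous ratio that we know of, by any method, is $O(\log k)$. It is due to Cheriyan and Vetta [CV07], who also obtained a constant when one set of terminals has to be $k$-connected. Our second result gives a constant for all requirements.

**Theorem 2.** *There is a deterministic polynomial-time combinatorial algorithm that finds a feasible solution to Metric Vertex-SND of length at most a constant times the optimum of Metric Edge-SND. In particular, it is a constant-factor approximation for both problems.*

Our constants are large, and Theorem 1 does not compete with Jain's factor 2. We also leave one case of the question in [GGK+18] open: a combinatorial constant factor when the lengths are not metric *and* each edge may be bought only once.

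### 1.1 Our Techniques

The logarithm arises from grouping demands into levels of similar requirement and buying copies of one Steiner forest per level. An optimal network can use the same edges for all levels (§A), so the levels have to share.

**Local Moves.** We ask only that a terminal with requirement $r$ lie in $2r$ trees of our collection. These trees need not contain its mate. A move adds or drops one tree. A final clean-up step turns the collection into a feasible network.

**The Potential.** Following [GGK+18], a tree pays for its length and for its *width*. Our widths come from one moat-growing run per level, and they pay for the clean-up. Each terminal also has a *price*, which is halved whenever one more tree covers it. A tree collects the prices of terminals from all levels, and this is how the levels come to share edges.

**The Proof.** If no tree is worth dropping, the cost is essentially bounded by the prices weighted by the requirements. If no tree is worth adding, we turn the prices into one dual solution for all levels together.

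**Vertex Connectivity.** We replace terminals by expanders on nearby vertices and wire the expanders together along a Multi-SND solution. The main work is to show that sufficiently large expanders are affordable, and that the ones carrying through traffic can be made disjoint.

### 1.2 Related Work

We use the moat-growing method of [AKR95, GW95] and its analysis. Potentials that reward repeated coverage appear in the work of Filmus and Ward [FW12]. Traub and Zenklusen [TZ22] apply non-oblivious local search to Steiner Tree and tree augmentation. Primal-dual algorithms are still being improved even for 2-edge-connected spanning subgraphs [DI26].

The star lower bound and the selection of terminals with disjoint balls in §5 follow [CV07]. Using expanders to tolerate vertex failures is a classical idea [AC88]. Reducing degrees by splitting off underlies the parsimonious property of Goemans and Bertsimas [GB93].

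For $k$-connected *spanning* subgraphs, constant factors are known with metric costs [KR96] and, recently, with arbitrary costs [BN26]. With general demands and non-metric costs, vertex connectivity admits no constant factor under standard assumptions [KKL04].

## 2 Preliminaries

For Multi-SND we may pass to shortest-path distances. So throughout, the graph is complete on $V$ and $d$ satisfies the triangle inequality. Distances may be zero.

Let $f(S)$ be the largest requirement of a demand separated by $S\subseteq V$, or $0$ if there is none. The *cut relaxation* is
$$\mathrm{LP}=\min\Big\{\sum_e d_ex_e \;:\; x(\delta(S))\ge f(S)\ \text{for all } S,\ x\ge0\Big\}.$$
A *packing* is a vector $y\ge 0$ with $\sum_{S:e\in\delta(S)}y_S\le d_e$ for every edge $e$. By weak duality, every packing satisfies $\sum_S f(S)y_S\le \mathrm{LP}$.

**Levels.** For Theorem 1 we round each requirement up to a power of 4. We also give each demand its own copies of its endpoints, at distance zero from the originals. These copies are the *terminals*. A terminal $v$ has one *mate* $\bar v$, a *level* $i(v)\ge0$, and requirement $r_v=4^{i(v)}$. Let $\Lambda\le4\,\mathrm{LP}$ be the value of the cut relaxation of this instance.

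**Moats.** A *moat-growing process* maintains a forest and a packing $y$, starting with no edges and $y=0$. It raises $y_S$ for some components $S$ of the forest. When the constraint of an edge between two components becomes tight, that edge is inserted; simultaneous insertions are handled one at a time. Each set that was ever raised spans a subtree of the forest. Hence a path in the forest has at most two edges in the cut of such a set.

**Width.** For each level $i$ we run the process of [AKR95, GW95]. A component is *active* if it separates a demand of level $i$, and all active components are raised at unit speed until none is left.

Each active component has a *leader*. Initially each terminal of level $i$ leads its singleton. If two components merge into an active one, at least one of them was active. Among the leaders of the active parts, one with the largest $d(v,\bar v)$ leads the union. The *width* $w_v$ of a terminal is the time at which it stops being a leader.

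**Lemma 3.**

(a) *Every terminal satisfies $w_v\le d(v,\bar v)/2$.*

(b) *Distinct terminals $u,v$ of the same level satisfy $d(u,v)\ge2\min\{w_u,w_v\}$.*

(c) *The widths on level $i$ sum to at most $\Lambda/4^i$. Hence $\sum_v w_v\le\frac43\Lambda$.*

*Proof.* (a) Suppose $v$ leads $S$ at time $\tau$, and let $\{u,\bar u\}$ be a demand of the same level separated by $S$. Induction over the merges gives $d(v,\bar v)\ge d(u,\bar u)$. Up to time $\tau$, the terminals $u$ and $\bar u$ were in different active components. Since $y$ is a packing, $d(u,\bar u)\ge2\tau$.

(b) Up to time $\min\{w_u,w_v\}$, the terminals $u$ and $v$ were in different active components.

(c) The widths on level $i$ sum to $\sum_Sy_S$, and every raised set has $f(S)\ge4^i$. ∎

For a tree $T$, possibly a single vertex, let $w(T)$ be the largest width of a terminal in $T$, or $0$ if there is none. Define
$$\phi(T)=d(T)+w(T).$$

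## 3 The Local Search Algorithm

A *cover* is a multiset $\mathcal A$ of trees in which every terminal $v$ lies in $n_v\ge2r_v$ trees. The *price* of $v$ and the *potential* of the cover are
$$\pi_v=w_v\,2^{-(n_v-2r_v)},\qquad \Phi(\mathcal A)=\sum_{T\in\mathcal A}\phi(T)+2\sum_v\pi_v .$$
We write $\pi(T)$ for the total price of the terminals in $T$.

The algorithm starts with $2r_v$ copies of the single-vertex tree $\{v\}$ for each terminal $v$. It performs the following moves as long as they decrease $\Phi$.

**Add moves.** Add any tree $T$ to $\mathcal A$. This changes $\Phi$ by $\phi(T)-\pi(T)$.

**Drop moves.** Remove a tree $T$ from $\mathcal A$, and add $\{v\}$ for each terminal $v\in T$ that had $n_v=2r_v$. Such a terminal contributes $w_v=\pi_v$ to the change in $\Phi$. Every other terminal of $T$ contributes $2\pi_v$. So the change is at most $2\pi(T)-\phi(T)$.

A local optimum therefore satisfies
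$$\pi(T)\le\phi(T)\quad\text{for every tree }T, \tag{A}$$
$$\phi(T)\le2\pi(T)\quad\text{for every }T\in\mathcal A. \tag{D}$$

**Clean-up.** Let $H$ be the multigraph formed by the trees of $\mathcal A$, each with its own copies of its edges. Being joined by $4^i$ edge-disjoint paths in $H$ is an equivalence relation; let $\mathcal K_i$ be its set of classes. For each level $i$, compute an edge set $F_i$ as follows.

1. Contract the classes of $\mathcal K_i$.
2. Scan the edges of the level-$i$ moat forest in order of insertion, and skip those that close a cycle or are loops.
3. Of the resulting forest, keep the edges that lie on the path between the ends of some demand of level $i$.

Output $H$ together with $4^i$ copies of each $F_i$.

## 4 In Which Parallel Edges Are Allowed

The analysis rests on two lemmas, both proved in §6. The first says that the widths pay for the clean-up on all levels together.

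**Lemma 4.** *For every cover $\mathcal A$, the clean-up returns a feasible solution of length at most $\frac83\sum_{T\in\mathcal A}\phi(T)$.*

The second bounds the prices when no tree is worth adding.

**Lemma 5.** *If numbers $0\le\pi_v\le w_v$ satisfy* (A), *then $\sum_vr_v\pi_v\le512\,\Lambda$.*

**Corollary 6.** *The clean-up of a local optimum has length at most $22000\cdot\mathrm{LP}$.*

*Proof.* Since $j2^{-j}\le\frac12$ for all integers $j\ge0$, we have $(n_v-2r_v)\pi_v\le w_v/2$. By (D) and Lemma 3(c),
$$\sum_{T\in\mathcal A}\phi(T)\le2\sum_vn_v\pi_v\le4\sum_vr_v\pi_v+\tfrac43\Lambda. \tag{1}$$
By Lemma 5 this is at most $2050\,\Lambda$. Now apply Lemma 4 and $\Lambda\le4\,\mathrm{LP}$. ∎

Together with the implementation in §B, this proves Theorem 1.

## 5 In Which Parallel Edges Are Forbidden

We return to the original vertices and requirements, with $k\le |V|-1$. Let $B(v,R)$ denote the closed ball of radius $R$ around $v$.

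**The lower bound.** For each vertex $v$, fix an order of $V$ by distance from $v$, starting with $v$. Let $N(v,r)$ consist of the first $r+1$ vertices, and put $\operatorname{star}(v,r)=\sum_{z\in N(v,r)}d(v,z)$. The ratio $\operatorname{star}(v,r)/r$ is nondecreasing in $r$, and
$$\operatorname{star}(u,r)\le\operatorname{star}(v,r)+(r+1)\,d(u,v). \tag{2}$$
Let $k_v$ be the largest requirement at $v$, and define
$$\Gamma=\mathrm{LP}+\sum_v\operatorname{star}(v,k_v).$$
In any solution to Metric Edge-SND, $v$ has at least $k_v$ distinct neighbors. So $\Gamma$ is at most three times the optimum of that problem. It suffices to find a solution to Metric Vertex-SND of length $O(\Gamma)$.

**Clients and cores.** The *size* of a demand is its requirement rounded up to a power of 4. For each vertex, and each size occurring among its demands, we create a *client* $s$ located at that vertex. Each demand thus joins two clients of its own size. Let $q_s$ be the size of $s$, and let $r_s\in(q_s/4,q_s]$ be the largest requirement among its demands. Put
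$$\rho_s=\operatorname{star}(s,r_s)/r_s,\qquad B_s=B(s,2\rho_s).$$
The sizes of the clients at a vertex $v$ sum to $O(k_v)$. Together with Markov's inequality, this gives
$$\sum_sq_s\rho_s=O(\Gamma),\qquad |B_s|\ge q_s/8. \tag{3}$$

For each size, scan the clients of that size by nondecreasing $\rho_s$. If $B_s$ meets $B_c$ for an earlier *core* $c$ of that size, assign $s$ to $c$. Otherwise $s$ becomes a core and is assigned to itself. Thus cores of equal size have disjoint balls, and every client $s$ is within $4\rho_s$ of its core. For a core $c$, let $\hat r_c$ be the largest $r_s$ of a client assigned to it.

**Access edges.** We join each client $s$, with core $c$, to all vertices of $N(c,r_s)$. Here and below, loops and repeated edges are omitted. By (2), both $\operatorname{star}(c,r_s)$ and the length of these edges are $O(q_s\rho_s)$. So the access edges have total length $O(\Gamma)$, and
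$$\sum_c\operatorname{star}(c,\hat r_c)=O(\Gamma). \tag{4}$$

**Sparse and dense cores.** Two distinct cores are *partners* if some demand joins clients assigned to them. Let $K$ be an absolute constant, fixed in §7.3. For a core $c$, let $R_c$ be the least radius with $|B(c,R_c)|\ge Kq_c$, or $\infty$ if there is none. Its *reach* is
$$\ell_c=\min\big\{R_c,\ \max_{c'\text{ partner of }c}d(c,c')\big\},$$
and $\ell_c=0$ if $c$ has no partner. Call $c$ *sparse* if $R_c>10(\ell_c+\rho_c)$, and *dense* otherwise.

We prove the next three lemmas in §7. The first lets us spend $O(q_c\ell_c)$ on every core.

**Lemma 7.** $\sum_cq_c\ell_c=O(\Gamma)$.

**Lemma 8.** *In polynomial time we can find edges of length $O(\Gamma)$ that, with the access edges, satisfy every demand whose two cores coincide or include a sparse core.*

**Lemma 9.** *In polynomial time we can find edges of length $O(\Gamma)$ that, with the access edges, satisfy every demand whose two cores are distinct and dense.*

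Here "satisfy" refers to internally vertex-disjoint paths. The union of the three edge sets proves Theorem 2.

## 6 Proofs: The Locality Gap

### 6.1 Bounding the Clean-up

Let $m_i(\tau)$ be the number of classes of $\mathcal K_i$ that contain a terminal of level $i$ and width greater than $\tau$. The first step is the degree argument of [AKR95, GW95], applied after contraction.

**Lemma 10.** $d(F_i)\le2\int_0^\infty m_i(\tau)\,d\tau$.

*Proof.* Fix a time $\tau$ of the level-$i$ process at which no edge is inserted. The classes of $\mathcal K_i$ and the edges inserted before $\tau$ connect $V$ into *blocks*. Each block is a union of classes, and also a union of components at time $\tau$. Call a block active if it contains an active component. It then contains a leader, so there are at most $m_i(\tau)$ active blocks.

Because of the scanning order, the edges of $F_i$ inserted after $\tau$ form a forest on the blocks. An inactive block separates no demand of level $i$. Every edge of $F_i$ lies on the path of such a demand, so no inactive block has degree one. The degrees of the active blocks therefore sum to at most $2m_i(\tau)$.

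An edge of $F_i$ that leaves an active component was inserted after $\tau$, so it also leaves the block of that component. Hence $\sum_{S\text{ active}}|\delta(S)\cap F_i|\le2m_i(\tau)$. All edges of $F_i$ are tight, so the left side integrates over $\tau$ to $d(F_i)$. ∎

**Lemma 11.** *Let $a(\tau)$ be the number of trees $T\in\mathcal A$ with $w(T)>\tau$. Then $\sum_i4^im_i(\tau)\le\frac43a(\tau)$.*

*Proof.* Scan the terminals of width greater than $\tau$ by nonincreasing level. Put $v$ into a set $U$ if, for every earlier $u\in U$, the graph $H$ has fewer than $r_v$ edge-disjoint $u$–$v$ paths. Let $r(U)=\sum_{v\in U}r_v$.

Each scanned terminal of level $i$ shares its class in $\mathcal K_i$ with a member of $U$ of level at least $i$. Therefore
$$\sum_i4^im_i(\tau)\le\sum_{v\in U}\sum_{i\le i(v)}4^i\le\tfrac43\,r(U).$$

Next we build a set $Z$ of at most $r(U)$ edges whose removal from $H$ separates all members of $U$ from each other. When $v$ enters $U$, its component in $H-Z$ contains at most one earlier member $u$. If there is one, we add to $Z$ a $u$–$v$ cut with fewer than $r_v$ edges.

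A tree with $j\ge1$ members of $U$ has width greater than $\tau$ and has at least $j-1$ edges in $Z$. Summing over the trees,
$$2r(U)\le\sum_{v\in U}n_v\le a(\tau)+|Z|\le a(\tau)+r(U).$$
So $r(U)\le a(\tau)$. ∎

*Proof of Lemma 4.* A cut that separates a demand of level $i$ either splits a class of $\mathcal K_i$ or contains an edge of $F_i$. In both cases it contains at least $4^i$ edges of the output, so the output is feasible. By Lemmas 10 and 11,
$$\sum_i4^id(F_i)\le\tfrac83\int_0^\infty a(\tau)\,d\tau=\tfrac83\sum_{T\in\mathcal A}w(T).$$
Adding $d(H)=\sum_Td(T)$ gives the bound. ∎

### 6.2 Bounding the Prices

We now prove Lemma 5. Terminals of price zero play no role, and we ignore them. Put $W=\sum_vr_v\pi_v$.

We use (A) in the following form. If a nonempty set $U$ of terminals lies in a connected subgraph of length $L$, then
$$\pi(U)\le L+\max_{u\in U}w_u. \tag{5}$$
Indeed, any other terminal of the subgraph can be replaced by the original vertex at its location.

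The plan is to grow moats of thickness proportional to $\pi_v$ around each terminal $v$. The danger is that they run through earlier moats and reach $\bar v$. To prevent this we first discard some terminals.

**Shadows.** The *key* of $v$ is $\kappa_v=2^{i(v)}\pi_v$. The *shadow* of a terminal $a$ on level $i$ is the set of terminals $u$ of level $i$ with
$$\kappa_u\le\kappa_a,\qquad d(u,a)\le\kappa_a/2^i,\qquad d(u,a)<w_u/2 .$$

**Lemma 12.** *The shadow of $a$ on level $i$ has total price at most $\frac52\,\kappa_a/2^i$.*

*Proof.* Put $D=\kappa_a/2^i$. Let $u,u'$ be distinct members of the shadow with $w_u\le w_{u'}$. By Lemma 3(b),
$$2w_u\le d(u,a)+d(u',a).$$
The right side is at most $2D$, and it is less than $(w_u+w_{u'})/2$. So $w_u\le D$ and $w_{u'}>3w_u$.

Hence the widths of all members except the widest sum to at most $\frac32D$, and so do their prices. The widest member has price at most $D$, because its key is at most $\kappa_a$. ∎

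*Discard* every terminal $u$ that lies in the shadow of some terminal $a$ with $i(a)\ge i(u)+4$. By Lemma 12, the discarded terminals contribute to $W$ at most
$$\sum_a\ \sum_{i\le i(a)-4}4^i\cdot\tfrac52\,\kappa_a/2^i\ \le\ \tfrac5{16}\sum_a2^{i(a)}\kappa_a=\tfrac5{16}W. \tag{6}$$

**One packing for all levels.** Start a new moat-growing process. The remaining terminals take turns in order of nondecreasing key. In its turn, $v$ raises the component that currently contains it, by a total amount of $\pi_v/352$.

**Lemma 13.** *Every set raised by $v$ lies within distance $\pi_v/4$ of $v$.*

*Proof.* We use induction over the turns. Consider the end of $v$'s turn, and let $z$ lie in a set raised by $v$. Let $P$ be the forest path from $v$ to $z$, and let $L$ be its length. Let $U$ be the set of terminals that raised some $S$ for which $P$ has an edge in $\delta(S)$.

The edges of $P$ are tight, and $P$ crosses each raised set at most twice. Hence
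$$176\,L\le\pi(U). \tag{7}$$

Each $u\in U$ is within $\pi_u/4$ of a vertex of $P$. This holds by induction for $u\neq v$, and trivially for $u=v$. In particular, $d(u,v)\le L+\pi_u/4$. Put $D_u=\kappa_v/2^{i(u)}$. Since $\kappa_u\le\kappa_v$, we have $\pi_u\le D_u$. We split $U$ into three parts.

*The part $U_1$, where $w_u\le4L$.* Attaching these terminals to $P$ gives a connected subgraph of length at most $L+\pi(U_1)/4$. By (5), $\pi(U_1)\le5L+\pi(U_1)/4$. So $\pi(U_1)\le7L$.

*The part $U_2$, where $w_u>4L$ and $D_u\le2L$.* These terminals are within $\frac32L$ of $v$. By Lemma 3(b), no two of them have the same level. Their values $D_u$ are therefore distinct terms of a geometric sequence with ratio 2. So $\pi(U_2)\le4L$.

*The part $U_3$, where $w_u>4L$ and $D_u>2L$.* Here $L+\pi_u/4$ is less than both $w_u/2$ and $D_u$. So $u$ lies in a shadow of $v$. As $u$ was not discarded, $i(u)\ge i(v)-3$. By Lemma 12,
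$$\pi(U_3)\le\tfrac52\sum_{i\ge i(v)-3}\kappa_v/2^i\le40\,\pi_v.$$

With (7) we get $176L\le11L+40\pi_v$. Hence $d(v,z)\le L\le\pi_v/4$. ∎

*Proof of Lemma 5.* By Lemma 3(a), $d(v,\bar v)\ge2w_v>\pi_v/4$. So by Lemma 13, every set raised by $v$ separates $v$ from $\bar v$, and has $f(S)\ge r_v$. Weak duality and (6) give
$$\Lambda\ge\frac1{352}\cdot\frac{11}{16}\,W=\frac W{512}.\qquad∎$$

## 7 Proofs: Vertex Connectivity

### 7.1 Bounding the Reaches

The *core instance* asks for $q_c$ edge-disjoint paths between every two partners $c,c'$. Its cut relaxation has value $O(\Gamma)$. To see this, multiply an optimal fractional solution of the original instance by 4, and add $q_s$ copies of the edge from each client $s$ to its core. The result is feasible, and (3) bounds the added length.

*Proof of Lemma 7.* By (3), the cores with $\ell_c\le20\rho_c$ contribute $O(\Gamma)$. Consider only the other cores. For them, $B_c$ has radius less than $\ell_c/10$.

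Scan these cores, of all sizes together, by nonincreasing reach. If an earlier selected core $c$ satisfies $d(u,c)\le(\ell_u+\ell_c)/10$, *charge* the current core $u$ to $c$. Otherwise select $u$ and charge it to itself.

For each selected $c$, give weight $dz$ to the ball $B(c,z)$, for $0\le z<\ell_c/10$. Any two selected cores are farther apart than the sum of these radii, so this is a packing. Each of the balls separates its center from a partner. Weak duality for the core instance gives
$$\sum_{c\text{ selected}}q_c\ell_c=O(\Gamma).$$

It remains to show that the cores charged to $c$ contribute $O(q_c\ell_c)$. Their balls $B_u$ lie in $B(c,0.3\,\ell_c)$. This set has fewer than $Kq_c$ vertices, because $0.3\,\ell_c<R_c$.

Fix $j\ge0$, and consider the cores $u$ charged to $c$ with $2^{-j-1}\ell_c<\ell_u\le2^{-j}\ell_c$. Suppose the balls of two such cores $u,u'$ meet. Then all of $B_{u'}$ is within distance
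$$2\rho_u+4\rho_{u'}<\ell_u/10+\ell_{u'}/5<\ell_u\le R_u$$
of $u$. Hence $q_{u'}/8\le|B_{u'}|<Kq_u$.

So the cores of this group whose balls contain a given vertex have sizes within a factor $8K$ of each other. Their sizes are also distinct powers of 4, since cores of equal size have disjoint balls. Each vertex therefore lies in $O(1)$ of these balls, and
$$\sum_uq_u\le8\sum_u|B_u|=O(q_c).$$
The group contributes $O(2^{-j}q_c\ell_c)$, and we sum over $j$. ∎

### 7.2 Sparse Cores

*Proof of Lemma 8.* **The edges.** Let $c,c'$ be partners with $c$ sparse, and put $r^*=\min\{\hat r_c,\hat r_{c'}\}$. For each $r=0,\dots,r^*$ we buy a perfect matching between $N(c,r)\setminus N(c',r)$ and $N(c',r)\setminus N(c,r)$.

When $r$ increases by one, a vertex $a$ enters $N(c,r)$ and a vertex $a'$ enters $N(c',r)$. We reuse every edge of the previous matching that is still valid. On the side of $c$, only $a$ and the vertex previously matched to $a$ can now be unmatched. So at most two new edges are needed, each of length at most $d(c,a)+d(c,c')+d(c',a')$. By (2), all these matchings together have length
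$$O\big(\operatorname{star}(c',\hat r_{c'})+q_{c'}\,d(c,c')\big). \tag{8}$$

**Their length.** Since $c$ is sparse, $\ell_c<R_c$, and so $d(c,c')\le\ell_c$. Partners have equal size, so $R_{c'}\ge R_c-d(c,c')$. All of $B_c$ is therefore within distance $\ell_c+2\rho_c<R_{c'}$ of $c'$.

This has two consequences. First, $d(c,c')\le\ell_{c'}$. Second, $c'$ has at most $8K$ sparse partners, because their balls are disjoint, have at least $q_{c'}/8$ vertices each, and together have fewer than $Kq_{c'}$ vertices. By (4) and Lemma 7, the bounds (8) sum to $O(\Gamma)$.

**The paths.** Consider a demand $\{s,t\}$ with requirement $r$, whose cores $c,c'$ coincide or include a sparse core. Call each vertex of $N(c,r)\cap N(c',r)$, and each edge of the matching for $r$, a *rung*. There are $r+1$ rungs, and they are vertex-disjoint.

The access edges join $s$ to $N(c,r)$ and $t$ to $N(c',r)$. So each rung yields an $s$–$t$ path whose inner vertices lie in that rung. If the rung avoids $s$ and $t$, we take the path through the rung, which has an inner vertex. At most two rungs contain $s$ or $t$, so at most two of the paths equal the edge $st$. This leaves at least $r$ distinct internally disjoint paths. ∎

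### 7.3 Dense Cores

We need two known tools.

**Fact 14.** *There is an integer $\beta\ge1$ with the following property. For every power of four $m$, we can construct in time polynomial in $m$ a graph with $m$ vertices and $O(m)$ edges such that, after any vertex set $Y$ is deleted, a largest component has at least $m-\beta|Y|$ vertices.*

*Proof.* Gabber and Galil [GG81] give, for every square $m$, an explicit bounded-degree graph in which every set $S$ with $|S|\le m/2$ has at least $\eta|S|$ neighbors outside $S$. Here $\eta>0$ is an absolute constant.

Let $Z_1,Z_2,\dots$ be the components after deleting $Y$, by nonincreasing size. The set $S=Z_2\cup Z_4\cup\cdots$ has at most $m/2$ vertices and contains at least half of $Z_2\cup Z_3\cup\cdots$. Its outside neighbors lie in $Y$, so $|S|\le|Y|/\eta$. Take $\beta=\lceil1+2/\eta\rceil$. ∎

We call this graph an *expander*, and a fixed largest component its *bulk*. The bulk is empty if all vertices are deleted.

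*Splitting off* a vertex $v$ means pairing its edges, replacing each pair $av,vb$ by an edge $ab$, and deleting $v$ and all loops. In a metric this does not increase the length.

**Fact 15** (a special case of Mader's theorem [Mad78]). *In a multigraph whose degrees are all even, any vertex can be split off without reducing the edge-connectivity between any two other vertices.*

Such a pairing can be found with polynomially many maximum-flow computations.

Let $h$ be the least power of 4 greater than $16\beta$, and fix $K=h+2$. In the rest of this section all cores are dense. By (3) and Lemma 7,
$$\sum_cq_cR_c=O(\Gamma). \tag{9}$$
We buy edges in three steps.

**Step 1: Hubs.** For each core $c$, choose a *hub*
$$Q_c\subseteq B(c,R_c)\setminus N(c,\hat r_c),\qquad|Q_c|=hq_c.$$
This is possible because $|N(c,\hat r_c)|\le2q_c$. Buy an expander on $Q_c$. Join each vertex of $N(c,\hat r_c)$ to $2\beta$ vertices of $Q_c$, using disjoint sets for different vertices.

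For each $c$ these are $O(q_c)$ edges inside $B(c,R_c)$. By (9), their total length is $O(\Gamma)$.

**Step 2: Overlapping hubs.** Order the cores by nondecreasing size. For $z\in Q_c$, let $\operatorname{next}(z,c)$ be the first later core whose hub contains $z$, if there is one.

Call $c$ a *root* if $\operatorname{next}(z,c)$ is undefined for at least half of the vertices $z\in Q_c$. In that case, choose a set $P_c$ of $hq_c/4$ such vertices, the *ports* of $c$. A port of $c$ lies in no later hub, so different roots have disjoint ports.

If $c$ is not a root, its *parent* $p(c)$ is the core with the smallest $R$ among the cores $\operatorname{next}(z,c)$. Their hubs meet, so $d(c,p(c))\le R_c+R_{p(c)}$. Choose an injection $Q_c\to Q_{p(c)}$, and join each vertex to its image.

For a given vertex $z$ and core $a$, at most one core $c$ has $\operatorname{next}(z,c)=a$. Therefore
$$\sum_{c\text{ non-root}}|Q_c|\,R_{p(c)}\le2\sum_{c}\sum_{z}R_{\operatorname{next}(z,c)}\le2\sum_a|Q_a|\,R_a=O(\Gamma). \tag{10}$$
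Each edge bought for $c$ has length at most $2(R_c+R_{p(c)})$. By (9) and (10), this step costs $O(\Gamma)$.

**Step 3: Joining the roots.** Following parents from any core leads to a root, and sizes do not decrease on the way. Regard the roots as distinct new points at their locations. For every two partners of size $q$ whose roots differ, ask for $2\beta q$ edge-disjoint paths between these roots.

The cut relaxation of this Multi-SND instance has value $O(\Gamma)$. Indeed, take a fractional solution of the core instance, add $q_c$ copies of the edge from each non-root $c$ to its parent, and multiply by $2\beta$. The added length is $O(\Gamma)$ by (9) and (10). So Theorem 1 gives an integral solution of length $O(\Gamma)$. We may assume that no multiplicity exceeds the largest requirement.

Double every edge of this solution. Attach to each root $a$ a copy of $a$ by $4\beta q_a$ edges of length zero. Using Fact 15, split off all vertices except these copies. We obtain a multigraph $M$ on the roots with three properties:

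- $M$ has length $O(\Gamma)$.
- Each root $a$ has degree at most $4\beta q_a\le|P_a|$.
- If two partners of size $q$ have different roots, $M$ has $4\beta q$ edge-disjoint paths between these roots.

Give each edge of $M$ a port at each of its two ends, using no port twice, and buy the edge between these ports. For an edge $aa'$ of $M$ this costs at most $d(a,a')+R_a+R_{a'}$. Finally, buy an expander on each $P_a$. By (9), this step also costs $O(\Gamma)$.

### 7.4 Wrapping Up

*Proof of Lemma 9.* Let $H$ be the simple graph formed by the access edges and the edges of Steps 1–3. Consider a demand $\{s,t\}$ with requirement $r$ and size $q$, whose cores $c,c'$ are distinct and dense.

Let $X\subseteq V\setminus\{s,t\}$ have at most $r-1$ vertices if $st\notin H$, and at most $r-2$ vertices if $st\in H$. By Menger's theorem, it suffices to find an $s$–$t$ path that avoids $X$ and the edge $st$. Put $Y=X\cup\{s,t\}$, so that $|Y|\le r+1\le2q$. All bulks below refer to the deletion of $Y$. Each expander has at most $2\beta q$ vertices outside its bulk.

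*From $s$ to its hub.* Let $A=N(c,r)$ and $j=|A\setminus Y|$. Since $|A|=r+1\ge|Y|$ and $Q_c$ is disjoint from $A$,
$$j\ge|Y\setminus A|\ge|Y\cap Q_c|.$$
Moreover $j\ge1$. Otherwise $A=Y$, so $t\in A$ and $st$ is an access edge; but then $|Y|\le r<|A|$.

The vertices of $A\setminus Y$ are adjacent to $s$. In Step 1 they were joined to $2\beta j>\beta|Y\cap Q_c|$ distinct vertices of $Q_c$, and one of these is in the bulk. So $s$ has a neighbor in the component of $H-Y$ that contains the bulk of $Q_c$. The same holds for $t$ and $Q_{c'}$.

*From a hub to its root.* Let $u$ be a non-root core of size at least $q$. Since $|Q_u|>4\beta q$, the injection of Step 2 maps some vertex in the bulk of $Q_u$ into the bulk of $Q_{p(u)}$. Likewise, for a root $a$ of size at least $q$ we have $|P_a|>4\beta q$, so the bulks of $P_a$ and $Q_a$ meet.

Let $a,a'$ be the roots of $c,c'$. In $H-Y$, the bulk of $Q_c$ is thus connected to the bulk of $P_a$, and the bulk of $Q_{c'}$ to the bulk of $P_{a'}$.

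*Between the roots.* Suppose $a\ne a'$. The port sets are disjoint, so over all roots together at most $\beta|Y|\le2\beta q$ ports lie outside the bulks of their port sets. Each port serves at most one edge of $M$. Hence one of the $4\beta q$ edge-disjoint $a$–$a'$ paths in $M$ uses only ports in bulks. This path connects the bulks of $P_a$ and $P_{a'}$ in $H-Y$.

So $s$ and $t$ have neighbors in the same component of $H-Y$, which gives the required path. ∎

## A Notes on Treating the Levels Separately

Consider the diamond graphs of [IW91]. Start with an edge $st$ of length 1. In each of $L$ rounds, replace every edge by two parallel paths, each made of two edges of half the length. Every vertex created in round $j$ asks for $2^{L-j}$ edge-disjoint paths to $s$.

An edge present after round $j$ turns into a subgraph with $2^{L-j}$ edge-disjoint paths between its ends. So the final graph is feasible, and its length is $2^L$.

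Round $j$ creates $\Omega(4^j)$ vertices at pairwise distance at least $2^{-j}$, so any tree containing them has length $\Omega(2^j)$. Buying $2^{L-j}$ copies of such a tree for every $j$ costs $\Omega(L\,2^L)$. This is $\Omega(\log k)$ times the optimum.

## B Making the Algorithm Polynomial

### B.1 Finding Moves

We use the prize-collecting Steiner tree algorithm of [GW95], whose guarantee is stated in the following form in [CRW04]. Given a root and penalties $p_v\ge0$, it finds in polynomial time a tree $T$ containing the root such that
$$d(T)+2p(V\setminus T)\le2d(T^*)+2p(V\setminus T^*)$$
for every tree $T^*$ containing the root.

For each terminal $v$, delete the terminals wider than $v$, and run this algorithm with root $v$ and $p=\pi/2$. The resulting tree $T_v$ has width $w_v$. For every tree $T^*$ in which $v$ is a widest terminal, it satisfies
$$\pi(T_v)-\phi(T_v)\ge\pi(T^*)-2\phi(T^*). \tag{11}$$

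### B.2 Convergence

Let $r_{\rm tot}=\sum_vr_v$ and $\varepsilon=\max_vw_v/r_{\rm tot}$. If $\varepsilon=0$, the initial cover has potential zero and we stop. Otherwise we perform every improving drop move, and we add a tree $T_v$ whenever this decreases $\Phi$ by at least $\varepsilon$.

Initially $\Phi\le4r_{\rm tot}\max_vw_v$, so there are at most $4r_{\rm tot}^2$ add moves. Each drop removes an added tree or a single-vertex tree. Dropping an added tree creates at most one single-vertex tree per terminal, and an improving drop of a single-vertex tree creates none. So the running time is polynomial in the input size and $r_{\rm tot}$.

At the end, (D) holds. By (11), $\pi(T)\le2\phi(T)+\varepsilon$ for every tree $T$. The numbers $\max\{\pi_v-\varepsilon,0\}/2$ therefore satisfy (A). Lemmas 5 and 3(c) give
$$\sum_vr_v\pi_v\le1024\,\Lambda+\varepsilon\,r_{\rm tot}\le1025\,\Lambda.$$
By (1) and Lemma 4, the output has length $O(\mathrm{LP})$.

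### B.3 Large Requirements

It remains to make $r_{\rm tot}$ polynomial. In the original instance let $b=|V|^2\ge4$, and let group $g\ge0$ consist of the demands with $b^g\le r<b^{g+1}$. For each nonempty group, solve the instance with requirements $\lceil r/b^g\rceil\le b$, and buy $b^g$ copies of the solution. The union is feasible, and the running time is polynomial.

To bound the length, let $x$ be an optimal solution of the original cut relaxation. Define
$$x^g_e=\begin{cases}\min\{x_e,b^{g+1}\}&\text{if }x_e\ge b^{g-1},\\ 0&\text{otherwise.}\end{cases}$$
There are fewer than $b/2$ edges. So a cut separating a demand of group $g$ with requirement $r$ has $x^g$-value at least $r-b^g/2\ge r/2$. Hence $4x^g/b^g$ is feasible for the scaled instance of group $g$, and we spend $O(\sum_ed_ex^g_e)$ on that group.

Finally, fix an edge $e$. At most two groups satisfy $b^{g-1}\le x_e<b^{g+1}$, and the groups with $b^{g+1}\le x_e$ contribute a geometric series. So $\sum_gx^g_e\le4x_e$, and the total length is $O(\mathrm{LP})$. This completes the proof of Theorem 1. ∎
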